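\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem*{remark*}{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\var}{\mathsf{var}}

\begin{document}

\title{No Acceleration Beyond Log-Concavity:\\ Tight Lower Bounds for Sampling from Poincar\'e to Log-Sobolev}
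\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Functional inequalities are the standard route to sampling guarantees for densities that are not log-concave. Under a Poincar\'e inequality with condition number $\kappa$ in dimension $d$, no known guarantee improves on order $\kappa d$ steps. We study two questions: (1)~\emph{Is the dependence on the dimension necessary?} (2)~\emph{Can the dependence on $\kappa$ be accelerated?}

We settle both for all Lata\l a--Oleszkiewicz inequalities, which interpolate between Poincar\'e ($\alpha=1$) and log-Sobolev ($\alpha=2$). Once $\kappa$ and $d$ are at least polylogarithmic in the problem parameters, every algorithm needs $\widetilde\Omega(\kappa\,d^{2/\alpha-1})$ adaptive rounds of queries. This remains true if it may make polynomially many queries per round, receives all derivatives of the potential, and starts from a nearly global minimizer. The proximal sampler attains the bound, so the adaptive complexity is $\widetilde\Theta(\kappa\,d^{2/\alpha-1})$. In particular, no discretization of the underdamped Langevin diffusion is accelerated on these classes.

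The hard targets are finite mixtures of log-concave densities. They are built from random mazes, which no algorithm crosses much faster than a random walk, and the mazes unlock one another along a butterfly network.
\end{abstract}

\section{Introduction}

We consider sampling from a density $\pi\propto\exp(-U)$ on $\R^d$, given the ability to evaluate the potential $U$ and its derivatives. When $U$ is not convex, the usual hypotheses are that $U$ is $L$-smooth and that $\pi$ satisfies a functional inequality with some constant $C$~\cite{VW19,CELSZ22,CCSW22}. Complexity is then measured in terms of $d$ and the condition number $\kappa=CL$.

Zhang, Chewi, Li, Balasubramanian and Erdogdu~\cite{ZCLBE23} analyzed underdamped Langevin Monte Carlo (ULMC) in this framework. They had two aims: to move past strong log-concavity, and to obtain \emph{acceleration}, that is, a complexity proportional to $\sqrt\kappa$. Under a Poincar\'e inequality they proved a bound of $\tO(\kappa^{3/2}d^2)$ at constant accuracy.

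Progress since then has been rapid. Acceleration has been achieved for strongly log-concave targets~\cite{CCLZ26a,YGC26}. For well-conditioned targets in that class, $d^{o(1)}$ queries suffice~\cite{Ope26}, and subpolynomial methods now extend beyond log-concavity~\cite{GYH26}. These advances leave one cost untouched. Under a Poincar\'e inequality, the bound on the mixing time of the Langevin diffusion itself, from a cold start and in units of $1/L$, is $\kappa d$. Nothing obliges an algorithm to imitate the diffusion, which raises two questions.
\begin{enumerate}[itemsep=0em]
\item \emph{Does sampling require a polynomial dependence on $d$ once the log-Sobolev inequality is weakened?}
\item \emph{Can momentum, parallelism, or any other device accelerate sampling beyond log-concavity?}
\end{enumerate}

\subsection{Our Contributions}

The answer to the first question is yes, and the answer to the second is no. Both follow from a single lower bound (Theorem~\ref{thm:main}), which applies to all randomized algorithms with unlimited computation.
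\begin{itemize}[itemsep=0em]
\item Under a Poincar\'e inequality, sampling requires $\widetilde\Omega(\kappa d)$ queries.
\item Under a Lata\l a--Oleszkiewicz inequality of order $\alpha\in[1,2]$, it requires $\widetilde\Omega(\kappa\,d^{2/\alpha-1})$ queries. If the algorithm is given an initial distribution with R\'enyi divergence $\Delta\le d$ from $\pi$, the bound is $\widetilde\Omega(\kappa\,\Delta^{2/\alpha-1})$.
\item These are bounds on the number of \emph{rounds}, even with polynomially many queries per round. In that model they are tight up to logarithmic factors (Corollary~\ref{cor:tight}).
\end{itemize}

\paragraph{The Dependence on the Dimension.}
The exponent $2/\alpha-1$ appears in the analysis of the Langevin diffusion by Chewi, Erdogdu, Li, Shen and Zhang~\cite{CELSZ22}, and again for the proximal sampler~\cite{CCSW22}. We show that it belongs to the problem. To our knowledge, no polynomial lower bound in $d$ had been published under any of these inequalities at polylogarithmic $\kappa$ and constant accuracy.

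\paragraph{Acceleration.}
The rate of Cao, Lu and Wang~\cite{CLW23} for the underdamped diffusion loses its square-root gain when the Hessian has eigenvalues near $-L$. Theorem~\ref{thm:main} shows that every algorithm loses it. Our targets have a stationary point at the origin whose potential is within $1$ of the global minimum, so the obstruction is not the difficulty of optimization.

\paragraph{Total Number of Queries.}
The proximal sampler makes $\tO(\kappa\,d^{2/\alpha-1})$ calls to a sampler for a strongly log-concave density of condition number $3$. Our bound is therefore also tight for sequential algorithms up to the cost of one such call, which is the cost addressed by the subpolynomial methods of~\cite{Ope26,GYH26}.

\subsection{More Related Work}

\paragraph{Upper Bounds.}
Guarantees under isoperimetry were developed in~\cite{VW19,CELSZ22,CCSW22,ZCLBE23}, and their dimension dependence was improved in~\cite{FYC23,AC24,CCLZ26b}. Anari, Chewi and Vuong~\cite{ACV24} gave parallel algorithms under a log-Sobolev inequality.

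\paragraph{Lower Bounds.}
For log-concave targets, see~\cite{CDLLN23,ZS26b}, and~\cite{ZWS25,Dog26} for the parallel model. Without isoperimetry, sampling can require exponentially many queries~\cite{HZ25}. Lower bounds in Fisher information are given in~\cite{CGLL23}. The closest work is that of Zhou and Suzuki~\cite{ZS26a}, who study the first-order query complexity under strong log-concavity and under a log-Sobolev inequality, including the dependence on $\kappa$. We do not claim the sequential case $\alpha=2$ as new.

\paragraph{Sources of the Techniques.}
Hiding each group of coordinates until the previous one is solved is the zero-chain idea from optimization~\cite{CDHS20}. Our mazes are related to the glued trees of~\cite{CCD03} and the obfuscated paths of~\cite{GHV21}. The unlocking rule is that of a kinetically constrained spin model, such as the East model~\cite{AD02,CMRT08}. Proving functional inequalities through a decomposition into overlapping components is standard; see, for instance,~\cite{GLR18}.

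\subsection{Organization}

Section~\ref{sec:background} fixes the model and the class of targets. Section~\ref{sec:theorems} states the results, and Section~\ref{sec:examples} specializes them. Section~\ref{sec:sketch} outlines the argument, and Section~\ref{sec:conclusion} lists what remains open. The appendices contain the complete proofs.

\section{Background}\label{sec:background}

\subsection{Notation}

We write $\norm\cdot$ for the Euclidean and operator norms, identify a measure with its density, and abbreviate $q(f)=\int f\,dq$. The relations $\lesssim$ and $\gtrsim$ hide absolute constants, and a tilde over $\mathcal O$, $\Omega$ or $\Theta$ hides logarithmic factors. The R\'enyi divergence of order $p$ is $\mathcal R_p$; in particular $\mathcal R_\infty(\mu\,\|\,\pi)=\log\sup(\mu/\pi)$.

\subsection{Definitions and Assumptions}

\begin{definition}[Lata\l a--Oleszkiewicz Inequality~\cite{LO00}]
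For $\alpha\in[1,2]$, the measure $\pi$ satisfies $\mathsf{LO}(\alpha)$ with constant $C$ if, for all smooth $f$ and all $p\in(1,2)$,
\[
\pi(f^2)-\pi(|f|^p)^{2/p}\le C\,(2-p)^{2-2/\alpha}\,\pi(\norm{\nabla f}^2)\,.
\]
\end{definition}

The case $\alpha=1$ is equivalent to the Poincar\'e inequality $\var_\pi f\le C\,\pi(\norm{\nabla f}^2)$. The case $\alpha=2$ is equivalent to the log-Sobolev inequality $\mathsf{ent}_\pi(f^2)\le2C\,\pi(\norm{\nabla f}^2)$. We rescale space so that $L=1$, which makes $C$ equal to the condition number.

\begin{assumption}\label{as:class}
The potential $U$ is twice continuously differentiable, and:
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0em]
\item $\norm{\nabla^2U}\le1$ everywhere;
\item $\pi$ satisfies $\mathsf{LO}(\alpha)$ with constant $\kappa$;
\item $\nabla U(0)=0$, $U(0)\le\min U+1$, and $\pi(\norm\cdot)\le d$;
\item $\mathcal R_\infty(\pi_0\,\|\,\pi)\le\Delta$ for a centered Gaussian $\pi_0$ that is given to the algorithm.
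\end{enumerate}
\end{assumption}

We denote this class by $\cU_\alpha(d,\kappa,\Delta)$. Condition (c) is stronger than the normalization used in~\cite{ZCLBE23}, which only makes a lower bound stronger. Conditions (a) and (c) imply (d) with $\pi_0=\mathcal N(0,I_d)$ and $\Delta=\mathcal O(d\log d)$. Indeed, $U(x)\le U(0)+\norm x^2/2$, and half of the mass of $\pi$ lies in the ball of radius $2d$. Thus $\Delta\approx d$ is the cold start.

\begin{definition}[Algorithms]
In each round, an algorithm of \textbf{width} $W$ chooses at most $W$ points of $\R^d$ as a function of its random seed and the earlier answers. For each point, it receives the germ of $U$ there, and hence the value and all existing derivatives. After the last round it outputs a point. Its \textbf{error} is the total variation distance between the law of the output and $\pi$.
\end{definition}

Width $W=1$ is the ordinary query model.

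\section{Main Theorems}\label{sec:theorems}

\subsection{The Lower Bound}

\begin{theorem}[Lower Bound under $\mathsf{LO}(\alpha)$]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\alpha\in[1,2]$, let $d,W\ge1$ be integers, and let $\kappa\ge1$ and $\Delta\le d$. Put $\Lambda=\log(9d\kappa W)$, and suppose that $\min(\kappa,\Delta)\ge\Lambda^C$. Then every algorithm of width $W$ that uses at most
\[
\frac{\kappa\,\Delta^{2/\alpha-1}}{\Lambda^{C}}\quad\text{rounds}
\]
has error at least $0.99$ on some $U\in\cU_\alpha(d,\kappa,\Delta)$.
\end{theorem}

\begin{remark*}
The condition number may be far larger than the dimension. All of the hard targets have the same normalizing constant, so the algorithm may be told its value. They are also sparse, in that each coordinate interacts with only $\mathcal O(\Lambda)$ others.
\end{remark*}

\subsection{A Matching Upper Bound}

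The next statement combines two published results. We record it to show that Theorem~\ref{thm:main} cannot be improved.

\begin{proposition}[{From~\cite{CCSW22,ACV24}}]\label{prop:upper}
For $\kappa,\Delta\ge2$ and $\delta\in(0,1/2)$, there is an algorithm with error at most $\delta$ on $\cU_\alpha(d,\kappa,\Delta)$ that uses only gradients, has width $\mathrm{poly}(d,\kappa,\Delta,1/\delta)$, and takes $\tO(\kappa\,\Delta^{2/\alpha-1})$ rounds.
\end{proposition}

\begin{corollary}[Adaptive Complexity]\label{cor:tight}
Fix an error $\delta\in(0,1/2)$, and allow width $(d\kappa)^{c}$ for a sufficiently large constant $c$. In the range of Theorem~\ref{thm:main}, the optimal number of rounds on $\cU_\alpha(d,\kappa,\Delta)$ is $\widetilde\Theta(\kappa\,\Delta^{2/\alpha-1})$. Under Assumption~\ref{as:class}(a)--(c) alone, it is
\[
\widetilde\Theta\bigl(\kappa\,d^{2/\alpha-1}\bigr)\,.
\]
\end{corollary}

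\section{Examples}\label{sec:examples}

\begin{example}
Let $\kappa=\log^{c}d$ for a large constant $c$. The adaptive complexity is polylogarithmic under a log-Sobolev inequality, $\widetilde\Theta(\sqrt d)$ under $\mathsf{LO}(4/3)$, and $\widetilde\Theta(d)$ under a Poincar\'e inequality. In particular, no sampler with subpolynomial dimension dependence exists under $\mathsf{LO}(\alpha)$ for a fixed $\alpha<2$.
\end{example}

\begin{example}
Consider ULMC under a Poincar\'e inequality. With $L=1$, the result of~\cite{CLW23} gives mixing in continuous time $\tO(\kappa d)$. A perfect discretization with constant step size would therefore need $\tO(\kappa d)$ steps, against the $\tO(\kappa^{3/2}d^2)$ of~\cite{ZCLBE23}. By Theorem~\ref{thm:main}, no choice of friction, integrator, Metropolis correction or tempering schedule beats this ideal count by more than logarithmic factors.
\end{example}

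\begin{example}
Let $\Delta$ be polylogarithmic, so that the start is nearly warm. Then $\widetilde\Theta(\kappa)$ rounds are needed for every $\alpha$, already when $d$ is polylogarithmic in $\kappa$. In contrast, strongly log-concave targets can be sampled from a warm start with $\tO(\sqrt\kappa\,d^{1/4})$ sequential queries~\cite{CCLZ26a}.
\end{example}

\section{Proof Sketches}\label{sec:sketch}

\subsection{The Factor $\kappa$: One Maze}

In a block of $b\asymp\Lambda$ coordinates, we place most of the mass in a small bump at a secret location, the \emph{exit}. The bump is joined to a Gaussian at the origin by a network of narrow tubes. The network is a random graph with $n$ very large levels, and each interior vertex has two edges up and two edges down. It is a union of paths that lead to the exit, so its Poincar\'e constant is $\tO(n^2)$.

The vertices sit at random points of the sphere, and an algorithm can find them only by following tubes. The potential does not reveal which edges go up. Along any path that the algorithm explores, the level therefore behaves like a random walk. Exploring polynomially many paths gains only a logarithmic factor, and crossing the maze takes $\widetilde\Omega(n^2)$ rounds. We take $n\approx\sqrt\kappa$.

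\subsection{The Factor $d^{2/\alpha-1}$: A Network of Mazes}

We use $N\approx\Delta$ blocks, arranged in $T$ stages of $h$ blocks each. The entrance to a maze is present only when one of two parent blocks in the previous stage is at its exit. An algorithm must then cross $T$ mazes one after another.

It remains to check that this constraint does not damage the functional inequality. Call a block \emph{free} if it is away from its exit and its maze has an open entrance. We prove a Hardy inequality which says that a configuration with $\Phi$ free blocks relaxes at rate $\Phi/\kappa$. A set of measure $e^{-E}$ is either small inside the log-concave components, or consists of configurations with about $E$ blocks away from their exits. When the stages are wired as a butterfly, about $\min(E,h)$ of these blocks are free. The inequality $\mathsf{LO}(\alpha)$ asks for the rate $E^{2-2/\alpha}/\kappa$. Hence $h\approx N^{2-2/\alpha}$ suffices, and this leaves $T\approx N^{2/\alpha-1}$ stages.

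\section{Conclusion}\label{sec:conclusion}

Under smoothness and a functional inequality alone, the mixing time bound of the overdamped Langevin diffusion is the adaptive complexity of sampling, up to logarithmic factors. Acceleration requires further structure, such as convexity.

Our result has several limitations. The logarithmic factors are large, and the theorem says nothing when $\kappa$ is an absolute constant. For sequential algorithms, the remaining gap is the cost of one well-conditioned sampling problem, and we do not determine whether that cost multiplies our bound. Finally, our potentials are smooth and far from convex. The optimal rates for H\"older continuous gradients, and under a lower bound $\nabla^2U\succeq-K I_d$ with $K\ll L$, are not settled here.

\begin{thebibliography}{CELSZ22}\small
\bibitem[AC24]{AC24} J.~Altschuler, S.~Chewi. Faster high-accuracy log-concave sampling via algorithmic warm starts. \emph{J. ACM}, 2024.
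\bibitem[ACV24]{ACV24} N.~Anari, S.~Chewi, T.-D.~Vuong. Fast parallel sampling under isoperimetry. \emph{COLT}, 2024.
\bibitem[AD02]{AD02} D.~Aldous, P.~Diaconis. The asymmetric one-dimensional constrained Ising model: rigorous results. \emph{J. Stat. Phys.}, 2002.
\bibitem[BCR06]{BCR06} F.~Barthe, P.~Cattiaux, C.~Roberto. Interpolated inequalities between exponential and Gaussian, Orlicz hypercontractivity and isoperimetry. \emph{Rev. Mat. Iberoam.}, 2006.
\bibitem[BGL14]{BGL14} D.~Bakry, I.~Gentil, M.~Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.
\bibitem[CCD+03]{CCD03} A.~Childs, R.~Cleve, E.~Deotto, E.~Farhi, S.~Gutmann, D.~Spielman. Exponential algorithmic speedup by a quantum walk. \emph{STOC}, 2003.
\bibitem[CCLZ26a]{CCLZ26a} F.~Chen, S.~Chewi, J.~Lu, M.~S.~Zhang. Accelerated high-accuracy sampling from a warm start via the proximal bouncy particle sampler. arXiv:2609.06905.
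\bibitem[CCLZ26b]{CCLZ26b} F.~Chen, S.~Chewi, J.~Lu, M.~S.~Zhang. High-accuracy simulation of Picard HMC, part I: Gaussian cloud correction. arXiv:2609.38710.
\bibitem[CCSW22]{CCSW22} Y.~Chen, S.~Chewi, A.~Salim, A.~Wibisono. Improved analysis for a proximal algorithm for sampling. \emph{COLT}, 2022.
\bibitem[CDHS20]{CDHS20} Y.~Carmon, J.~Duchi, O.~Hinder, A.~Sidford. Lower bounds for finding stationary points I. \emph{Math. Program.}, 2020.
\bibitem[CDL+23]{CDLLN23} S.~Chewi, J.~de Dios Pont, J.~Li, C.~Lu, S.~Narayanan. Query lower bounds for log-concave sampling. \emph{FOCS}, 2023.
\bibitem[CEL+22]{CELSZ22} S.~Chewi, M.~A.~Erdogdu, M.~Li, R.~Shen, M.~Zhang. Analysis of Langevin Monte Carlo from Poincar\'e to log-Sobolev. \emph{COLT}, 2022.
\bibitem[CGLL23]{CGLL23} S.~Chewi, P.~Gerber, H.~Lee, C.~Lu. Fisher information lower bounds for sampling. \emph{ALT}, 2023.
\bibitem[CLW23]{CLW23} Y.~Cao, J.~Lu, L.~Wang. On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics. \emph{Arch. Ration. Mech. Anal.}, 2023.
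\bibitem[CMRT08]{CMRT08} N.~Cancrini, F.~Martinelli, C.~Roberto, C.~Toninelli. Kinetically constrained spin models. \emph{Probab. Theory Related Fields}, 2008.
\bibitem[Dog26]{Dog26} E.~Dogariu. Sharp lower bounds for parallel log-concave sampling. arXiv:2611.15849.
\bibitem[FYC23]{FYC23} J.~Fan, B.~Yuan, Y.~Chen. Improved dimension dependence of a proximal algorithm for sampling. \emph{COLT}, 2023.
\bibitem[GHV21]{GHV21} A.~Gily\'en, M.~Hastings, U.~Vazirani. (Sub)exponential advantage of adiabatic quantum computation with no sign problem. \emph{STOC}, 2021.
\bibitem[GLR18]{GLR18} R.~Ge, H.~Lee, A.~Risteski. Simulated tempering Langevin Monte Carlo II: an improved proof using soft Markov chain decomposition. Preprint, 2018.
\bibitem[GYH+26]{GYH26} W.~Guo, B.~Yuan, Y.~He, J.~Liang, M.~Tao, Y.~Chen. Subpolynomial-query proximal sampling beyond log-concavity. arXiv:2611.03442.
\bibitem[HZ25]{HZ25} Y.~He, C.~Zhang. On the query complexity of sampling from non-log-concave distributions. \emph{COLT}, 2025.
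\bibitem[LO00]{LO00} R.~Lata\l a, K.~Oleszkiewicz. Between Sobolev and Poincar\'e. \emph{Geometric Aspects of Functional Analysis}, 2000.
\bibitem[Ope26]{Ope26} OpenAI. Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, September 2026.
\bibitem[VW19]{VW19} S.~Vempala, A.~Wibisono. Rapid convergence of the unadjusted Langevin algorithm: isoperimetry suffices. \emph{NeurIPS}, 2019.
\bibitem[YGC26]{YGC26} B.~Yuan, W.~Guo, Y.~Chen. Reflected proximal dynamics for accelerated high-accuracy log-concave sampling and beyond. arXiv:2610.16248.
\bibitem[ZCL+23]{ZCLBE23} M.~Zhang, S.~Chewi, M.~Li, K.~Balasubramanian, M.~A.~Erdogdu. Improved discretization analysis for underdamped Langevin Monte Carlo. \emph{COLT}, 2023.
\bibitem[ZS26a]{ZS26a} H.~Zhou, T.~Suzuki. Towards the query complexity of sampling under strong log-concavity and log-Sobolev inequalities. arXiv:2611.05813.
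\bibitem[ZS26b]{ZS26b} H.~Zhou, T.~Suzuki. On complexity of Gaussian sampling. arXiv:2610.20492.
\bibitem[ZWS25]{ZWS25} H.~Zhou, B.~Wang, M.~Sugiyama. The adaptive complexity of parallelized log-concave sampling. \emph{ICLR}, 2025.
\end{thebibliography}

\appendix

\section{The Hard Targets}\label{app:construction}

We build a random target with polylogarithmic smoothness constant, and rescale it in Appendix~\ref{app:final}.

\subsection{Parameters}

Let $X=d\kappa W$ and $\vartheta=2-2/\alpha\in[0,1]$, and set
\[
b=\lceil C_0\log X\rceil\,,\quad M=\lceil X^5\rceil\,,\quad \epsilon=X^{-2}\,,\quad n=\Bigl\lfloor\frac{\sqrt\kappa}{b^{15}}\Bigr\rfloor\,,\quad \tau=\Bigl\lfloor\frac{n^2}{128\,b}\Bigr\rfloor\,,\quad N_0=\Bigl\lfloor\frac\Delta{b^2}\Bigr\rfloor\,.
\]
The absolute constant $C_0$ is chosen large, and then the constant $C$ of Theorem~\ref{thm:main} is chosen large in terms of $C_0$. The hypothesis of the theorem then ensures that $X$ and $b$ exceed any absolute constant we need, and that $n\ge b$, $N_0\ge2$ and $d\ge b^{25}$.

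Let $h=2^D$ be the largest power of two not exceeding $\max(2,N_0^\vartheta)$. Put $T=\lfloor N_0/h\rfloor$ and $N=hT$. Then
\begin{equation}\label{eq:params}
h\ge N^\vartheta/2\,,\qquad T\ge N_0^{1-\vartheta}/4\,,\qquad 2\le D+1\le b\,,\qquad N\epsilon\le1/X\,.
\end{equation}

\subsection{Bumps}

Let $\gamma$ be the standard Gaussian density on $\R^b$, and let $k=b^2$. Define the probability densities
\[
\varphi(x)\propto\Bigl(1-\frac{\norm x^2}{2k}\Bigr)_+^k\,,\qquad \varphi_{p,s}(x)=s^{-b}\,\varphi\Bigl(\frac{x-p}s\Bigr)\quad(0<s\le1)\,.
\]
Put $s_0=1/(100\sqrt{2k})$, so that $\varphi_{p,s_0}$ is supported on the closed ball of radius $1/100$ about $p$. Call two densities $q,q'$ \emph{adjacent} if $\int\min(q,q')\ge1/2$.

\begin{lemma}\label{lem:bumps}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0em]
\item We have $\varphi\le2\gamma$. The densities $\gamma$ and $\varphi_{p,s}$, and all of their products, satisfy the Poincar\'e and log-Sobolev inequalities with constant $1$.
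\item The following pairs are adjacent: $\gamma$ and $\varphi$; $\varphi_{0,s}$ and $\varphi_{0,s'}$ when $1-\frac1{2b}\le s'/s\le1$; and $\varphi_{p,s}$ and $\varphi_{p',s}$ when $\norm{p-p'}\le s/2$.
\item If $q,q'$ are adjacent, then $(q(g)-q'(g))^2\le4\,(\var_qg+\var_{q'}g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $t\ge0$ we have $e^{-t}(1-t^2/k)\le(1-t/k)_+^k\le e^{-t}$. With $t=\norm x^2/2$, the Gaussian mean of $t^2/k$ is $(b^2+2b)/(4k)\le1/2$. Hence $\varphi\le2\gamma$. The Hessian of $-\log\varphi$ is at least the identity on its convex support, so the Bakry--\'Emery criterion applies~\cite{BGL14}.

(b) The first claim follows from (a). The second follows from $\varphi_{0,s'}\le(s/s')^b\varphi_{0,s}\le2\varphi_{0,s}$. For the third, $\int|\partial_1\varphi|=2\int\varphi(0,x')\,dx'\le4/\sqrt{2\pi}<2$, so the total variation distance is at most $\norm{p-p'}/s$.

(c) Let $\xi$ be the probability density proportional to $\min(q,q')$. As $\xi\le2q$, we have $|\xi(g)-q(g)|\le\sqrt{2\var_qg}$, and likewise for $q'$.
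\end{proof}

\subsection{One Block}

A \emph{maze} has $n$ levels of $M$ vertices each, and one further vertex $\star$. Consecutive levels are joined by a red and a blue perfect matching. Each vertex $a$, including $\star$, has a position $z_a$ on the unit sphere of $\R^b$. All matchings and positions are uniformly random and independent.

Choose a side $\sigma\in\{\pm1\}$, a color, and a vertex $a_1$ of level $1$. Following edges of that color gives vertices $a_1,\dots,a_n$. The corresponding \emph{route} is the following list of densities.
\begin{enumerate}[label=(\roman*),itemsep=0em]
\item First comes $\gamma$. Then come the densities $\varphi_{0,s}$, where $s$ decreases from $1$ to $s_0/2$ and increases back to $s_0$. This uses a fixed sequence of $\mathcal O(b\log b)$ scales for which consecutive densities are adjacent.
\item Next come the densities $\varphi_{p,s_0}$, where $p$ runs along the polygon
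\[
0,\ \sigma e_1,\ z_{a_1},\ \dots,\ z_{a_n},\ z_\star\,.
\]
On each segment we take $\lceil4/s_0\rceil+1$ equally spaced points, including both endpoints.
\end{enumerate}
There are $4M$ routes, of a common length $\ell\lesssim nb$. Consecutive entries are adjacent, and the last entry is the \emph{exit density} $\omega=\varphi_{z_\star,s_0}$.

A \emph{label} is either a pair (route, place in the route) or the additional symbol $\star$. A label $y$ has a density $q_y$, with $q_\star=\omega$. The label $\star$ has weight $1$, and every other label has weight
\[
w=\epsilon/(4M\ell)\,.
\]
Thus the labels other than $\star$ have total weight $\epsilon$, and $w\ge X^{-9}\ge e^{-b}$. The \emph{gate} on side $\sigma$ consists of the labels on the first quarter of the segment from $\sigma e_1$ to $z_{a_1}$, over all routes of that side.

\subsection{The Network}

The blocks are the pairs $v=(t,r)$ with stage $t\in\{1,\dots,T\}$ and row $r\in\{0,1\}^D$. Each block has its own coordinates $x_v\in\R^b$ and its own independent maze. For $t\ge2$, the block $(t,r)$ has two \emph{parents}: $(t-1,r)$ and $(t-1,r')$, where $r'$ is $r$ with the bit of index $t\bmod D$ flipped. The first parent \emph{controls} the gate on side $+1$, and the second controls the gate on side $-1$. Each block of stage less than $T$ has exactly two children; let $\mathrm{ch}(u)$ be the set of children of $u$.

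A configuration $y=(y_v)_v$ assigns a label to each block. A gate is \emph{open} if it is in stage $1$, or if the parent that controls it has label $\star$. A configuration is \emph{admissible} if no block has its label in a closed gate. For admissible $y$, let $m(y)$ be the product of the weights of its labels, divided by the normalizing constant $Z$. This constant does not depend on the mazes, and $1\le Z\le(1+\epsilon)^N\le2$. The target is
\begin{equation}\label{eq:target}
\pi=\sum_{y\text{ admissible}}m(y)\,Q_y\,,\qquad Q_y=\bigotimes_vq_{y_v}\otimes\mathcal N(0,I_{d-Nb})\,,
\end{equation}
and $U=-\log\pi$.

Let $\mathcal A$ be the event that, in every block, the vector $e_1$ and all of the positions have pairwise inner products at most $1/400$ in absolute value. A uniform unit vector $z$ satisfies $\mathbb P(\ip{z,e_1}\ge t)\le e^{-bt^2/2}$, so a union bound gives $\mathbb P(\mathcal A)\ge1-1/X$. In the rest of this appendix we assume $\mathcal A$.

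\subsection{Regularity}

We first give a local formula for $\pi$. Let $\nu_{uv}(x_v)$ be the weighted sum of the densities in the gate of $v$ controlled by $u$. Let $\mu_v(x_v)$ be the weighted sum over all remaining labels of $v$, including $\star$; in stage $1$ this means all labels. Let $\omega_v$ be the exit density of $v$. A tilde denotes division by $\gamma(x_v)$, and $\gamma_d$ is the standard Gaussian density on $\R^d$.

\begin{lemma}\label{lem:formula}
We have
\begin{equation}\label{eq:formula}
\frac{Z\pi}{\gamma_d}=\prod_u\frac{G_u}{\prod_{v\in\mathrm{ch}(u)}\tilde\mu_v}\,,\qquad
G_u=(\tilde\mu_u-\tilde\omega_u)\prod_{v\in\mathrm{ch}(u)}\tilde\mu_v+\tilde\omega_u\prod_{v\in\mathrm{ch}(u)}(\tilde\mu_v+\tilde\nu_{uv})\,.
\end{equation}
\end{lemma}

\begin{proof}
Group the admissible configurations by the set $F$ of pairs $(u,v)$ such that $y_v$ lies in the gate controlled by $u$. Call $u$ a tail and $v$ a head of $F$. Every tail has label $\star$, so this group contributes
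\[
\prod_v\tilde\mu_v\ \prod_{u\text{ tail of }F}\frac{\omega_u}{\mu_u}\ \prod_{(u,v)\in F}\frac{\nu_{uv}}{\mu_v}
\]
to $Z\pi/\gamma_d$. A set $F$ of parent--child pairs fails to occur only if two pairs share a head, or if some block is both a head and a tail. In both cases the displayed expression vanishes. Indeed, the two gates and the exit of a block have pairwise disjoint supports, as the first coordinate is at least $0.7$, at most $-0.7$, and at most $0.02$ in absolute value on them, respectively. We may therefore sum over all $F$. The sum factorizes over tails, and gives~\eqref{eq:formula}.
\end{proof}

\begin{lemma}[Smoothness]\label{lem:smooth}
The potential is twice continuously differentiable, and $\norm{\nabla^2U}\le L:=C_1b^{24}$ for an absolute constant $C_1$.
\end{lemma}

\begin{proof}
We first show that the density $q$ of every label satisfies
\begin{equation}\label{eq:tame}
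0\le\tilde q\le H\,,\qquad \norm{\nabla\tilde q}\,,\ \norm{\nabla^2\tilde q}\le P\,(\tilde q+e^{-k})\,,
\end{equation}
with $H=e^{\mathcal O(b\log b)}$ and $P\asymp k^3$. This is trivial for $q=\gamma$. Otherwise $q=\varphi_{p,s}$ with $s\ge s_0/2$, and $q(p)\le2s^{-b}\gamma(0)$. If $p=0$, then $q\le s^{-b}\varphi\le2s^{-b}\gamma$. If $p\ne0$, then $q$ is supported in the ball of radius $2$. In both cases $\tilde q\le H$.

Write $q=q(p)\,\psi_+^k$ with $\psi=1-\norm{x-p}^2/(2ks^2)$. Since $ks^2\gtrsim1$, the first two derivatives of $\psi$ are bounded by an absolute constant on the support of $q$. Moreover $\psi^{k-2}\le100\,(\psi^k+10^{-k})$ there. Hence
\[
\norm{\nabla q}\,,\ \norm{\nabla^2q}\lesssim k^2\,\bigl(q+10^{-k}q(p)\bigr)\,.
\]
The support lies in $\{\norm x^2\le2k\}$, where the first two derivatives of $1/\gamma$ are $\mathcal O(k/\gamma)$. There we also have $10^{-k}q(p)/\gamma\le2s^{-b}(e/10)^k\le e^{-k}$, because $k=b^2$. This proves~\eqref{eq:tame}.

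Now let $G$ be one of the functions $G_u$ or $\tilde\mu_v$. It is a nonnegative combination, of total weight at most $8$, of products of at most three functions $\tilde q$. The Gaussian labels give $G\ge w^3\ge e^{-3b}\ge H^2e^{-k}$. By~\eqref{eq:tame},
\[
\norm{\nabla G}\,,\ \norm{\nabla^2G}\lesssim P^2\,(G+H^2e^{-k})\lesssim P^2G\,.
\]
Therefore $\norm{\nabla^2\log G}\lesssim P^4\asymp b^{24}$. Each factor in~\eqref{eq:formula} involves at most three blocks, and each block appears in at most five factors. Summing the Hessians proves the lemma.
\end{proof}

\begin{lemma}[Normalization]\label{lem:normal}
We have $\nabla U(0)=0$, $U(0)\le\min U+1$, $\pi(\norm\cdot^2)\le2d$, and $\mathcal R_\infty(\gamma_d\,\|\,\pi)\le\Delta$.
\end{lemma}

\begin{proof}
Apart from the segments $[0,\pm e_1]$, every segment of every polygon stays at distance at least $0.7$ from the origin. So $\pi$ is even near $0$, and $\nabla U(0)=0$.

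Let $\rho$ be the weighted sum of the densities in part (i) of the routes of one block. It is maximal at $0$, and the scale $s_0/2$ gives $\rho(0)\ge w2^b\varphi_{0,s_0}(0)$. The other labels of the block contribute at most $2\varphi_{0,s_0}(0)$ at any point. Hence $\sup\pi/\pi(0)\le(1+2^{1-b}/w)^N\le e$.

Each $q_y$ has second moment at most $b+1$ by Lemma~\ref{lem:bumps}(a), which gives the third claim. Finally, a configuration made of Gaussian labels is admissible, so $\pi\ge\frac12w^N\gamma_d$, and $Nb+\log2\le\Delta$.
\end{proof}

\section{The Functional Inequality}\label{app:functional}

We continue to assume $\mathcal A$. For a bounded, locally Lipschitz function $f$, write $\cE(f)=\pi(\norm{\nabla f}^2)$. For a configuration $y$, let $S(y)=\{v:y_v\ne\star\}$. A block of $S(y)$ is \emph{free} if it is in stage $1$ or has a parent outside $S(y)$, that is, if one of its gates is open. Let $\Phi(y)$ be the number of free blocks.

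\subsection{A Hardy Inequality}

\begin{lemma}[One Block]\label{lem:block}
Consider one block in which at least one gate is open. Let $\mathcal Y$ be the set of labels other than $\star$ that do not lie in a closed gate. For every bounded, locally Lipschitz $g:\R^b\to\R$,
\[
w\sum_{y\in\mathcal Y}q_y(g^2)\le100\,\ell^2\,\Bigl(w\sum_{y\in\mathcal Y}q_y(\norm{\nabla g}^2)+\omega(\norm{\nabla g}^2)\Bigr)+2\epsilon\,\omega(g^2)\,.
\]
\end{lemma}

\begin{proof}
Put $e_y=q_y(\norm{\nabla g}^2)$. For a route $R$, let $\mathcal D(R)=e_\star+\sum_{y\in R\cap\mathcal Y}e_y$, and let $\overline{\mathcal D}$ be the average of $\mathcal D(R)$ over all $4M$ routes. Append $\star$ to each route. If $y$ and $y'$ are joined by a stretch of $R$ that avoids closed gates, then Lemma~\ref{lem:bumps} and the Cauchy--Schwarz inequality give
\[
(q_y(g)-q_{y'}(g))^2\le8\ell\,\mathcal D(R)\,.
\]
At least half of the routes avoid closed gates entirely, and each of these joins $\gamma$ to $\omega$. Hence $(\gamma(g)-\omega(g))^2\le16\ell\,\overline{\mathcal D}$. Every $y\in R\cap\mathcal Y$ is joined by such a stretch to one of the two ends of $R$, so
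\[
(q_y(g)-\omega(g))^2\le16\ell\,\mathcal D(R)+32\ell\,\overline{\mathcal D}\,.
\]
Sum over $y$, and use $4Mw\le1$:
\[
w\sum_{y\in\mathcal Y}(q_y(g)-\omega(g))^2\le48\,\ell^2\cdot4Mw\,\overline{\mathcal D}\le48\,\ell^2\,\Bigl(w\sum_{y\in\mathcal Y}e_y+e_\star\Bigr)\,.
\]
The lemma follows from $q_y(g^2)\le e_y+2\,(q_y(g)-\omega(g))^2+2\,\omega(g^2)$ and $w\,|\mathcal Y|\le\epsilon$.
\end{proof}

\begin{lemma}[All Blocks]\label{lem:hardy}
For every bounded, locally Lipschitz $f$,
\[
\sum_ym(y)\,\Phi(y)\,Q_y(f^2)\le100\,\ell^2\,\cE(f)+2N\epsilon\,\pi(f^2)\,.
\]
Moreover, $\var_\pi f\le202\,\ell^2\,\cE(f)$.
\end{lemma}

\begin{proof}
Fix a block $v$. Fix the labels of all other blocks, in a way that extends to an admissible configuration in which $v$ is free. In that configuration $y_v\ne\star$, so no child of $v$ has its label in a gate controlled by $v$. The admissible values of $y_v$ are thus exactly $\mathcal Y\cup\{\star\}$, and $v$ is free exactly when $y_v\in\mathcal Y$.

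Apply Lemma~\ref{lem:block} to $f$ as a function of $x_v$. Integrate over the other coordinates, multiply by the weights of the other labels, and sum over those labels. This gives
\[
\sum_{y\,:\,v\text{ free}}m(y)\,Q_y(f^2)\le100\,\ell^2\,\pi(\norm{\nabla_{x_v}f}^2)+2\epsilon\,\pi(f^2)\,.
\]
Summing over $v$ proves the first claim.

For the second, let $y^\star$ be the configuration with all labels equal to $\star$. Subtract a constant so that $Q_{y^\star}(f)=0$; then $m(y^\star)\,Q_{y^\star}(f^2)\le\cE(f)$. Every other configuration has $\Phi\ge1$, since a block of $S(y)$ of minimal stage is free. Hence $\pi(f^2)\le101\,\ell^2\,\cE(f)+\frac12\pi(f^2)$.
\end{proof}

\subsection{Counting Free Blocks}

\begin{lemma}\label{lem:butterfly}
Every configuration satisfies $\Phi\ge\min\{|S|/(2D+2),\ h/2\}$.
\end{lemma}

\begin{proof}
In each row that meets $S$, the block of $S$ of minimal stage is free. So $\Phi\ge h/2$ if some stage contains at least $h/2$ blocks of $S$.

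Suppose that no stage does. From each block of $S$, start a walk that moves to a uniformly random parent, and stop it after $D$ steps or on reaching stage $1$. A walk that leaves $S$ or reaches stage $1$ has visited a free block. A walk that makes $D$ steps has randomized every bit of its row, so it ends outside $S$ with probability at least $1/2$. Thus each walk visits a free block with probability at least $1/2$. On the other hand, each block has at most two children, so the expected number of walks that are at a given block after $j$ steps is at most $1$, for each $j\le D$. Therefore $|S|/2\le(D+1)\,\Phi$.
\end{proof}

\subsection{Completing the Proof of the Inequality}

We use the following criterion of Barthe, Cattiaux and Roberto~\cite[Theorem 18]{BCR06}. Let $\pi$ be a probability density and $\vartheta\in[0,1]$. Suppose that
\begin{equation}\label{eq:capacity}
\pi(A)\log^\vartheta\Bigl(1+\frac1{\pi(A)}\Bigr)\le B\,\cE(f)
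\end{equation}
whenever $A$ is a Borel set with $0<\pi(A)\le1/2$, and $f$ is a locally Lipschitz function with $\mathbf 1_A\le f\le1$ and $\pi(f=0)\ge1/2$. Then $\pi$ satisfies $\mathsf{LO}(\alpha)$, where $\vartheta=2-2/\alpha$, with a constant $\lesssim B$.

\begin{proposition}\label{prop:LO}
The target~\eqref{eq:target} satisfies $\mathsf{LO}(\alpha)$ with a constant $\lesssim b^4n^2$.
\end{proposition}

\begin{proof}
Take $A$ and $f$ as above, and write $\pi(A)=e^{-E}$. Then $\log(1+1/\pi(A))\le2E$. Since $f$ vanishes on half of the space, Lemma~\ref{lem:hardy} gives
\begin{equation}\label{eq:l2}
\pi(A)\le\pi(f^2)\le2\var_\pi f\lesssim\ell^2\,\cE(f)\,.
\end{equation}
This settles the case $E<3$. For $E\ge3$, split $\pi(A)\le\sum_ym(y)\,Q_y(f^2\mathbf 1_A)$ according to the size of $m(y)$.

\textbf{Heavy configurations.} If $m(y)\ge e^{-E/2}$, then $Q_y(A)\le e^{-E/2}$, so $Q_y(e^{E\mathbf 1_A/2})\le2$. The variational principle for entropy and the log-Sobolev inequality for $Q_y$ give
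\[
\frac E2\,Q_y(f^2\mathbf 1_A)\le\mathsf{ent}_{Q_y}(f^2)+Q_y(f^2)\log2\le2\,Q_y(\norm{\nabla f}^2)+Q_y(f^2)\,.
\]
By~\eqref{eq:l2}, these configurations contribute $\lesssim\ell^2\cE(f)/E\le\ell^2\cE(f)/E^\vartheta$ in total.

\textbf{Light configurations.} If $m(y)<e^{-E/2}$, then $m(y)\ge\frac12e^{-b|S(y)|}$ forces $|S(y)|\ge E/(4b)$. In particular $E\le4bN$, and~\eqref{eq:params} gives $E^\vartheta\le8bh$. Lemma~\ref{lem:butterfly} now yields
\[
\Phi(y)\ge\min\Bigl\{\frac E{8b^2},\ \frac h2\Bigr\}\ge\frac{E^\vartheta}{16\,b^2}\,.
\]
By Lemma~\ref{lem:hardy} and~\eqref{eq:l2}, these configurations contribute $\lesssim b^2\ell^2\cE(f)/E^\vartheta$.

Hence~\eqref{eq:capacity} holds with $B\lesssim b^2\ell^2\lesssim b^4n^2$.
\end{proof}

\section{The Exploration Lower Bound}\label{app:exploration}

Probabilities in this appendix are not conditioned on $\mathcal A$.

\subsection{Crossing One Maze}

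Consider the following game on a random maze. At the start, the \emph{known} vertices are those of level $1$, and the explorer is given their positions. In each round it may \emph{open} any vertices that were known at the start of that round. Opening a vertex reveals the unordered list of the positions of its neighbors in the matchings, without colors or levels, and those neighbors become known.

\begin{lemma}\label{lem:maze}
If the explorer opens at most $K\le M/8$ vertices in total, then a vertex of level $n$ becomes known within $\tau$ rounds with probability at most $32K^2/M+8Ke^{-b}$.
\end{lemma}

\begin{proof}
Expose the edges one at a time, as they are needed. At most $4K$ edges are exposed, and the far endpoint of each is uniform among at least $M-4K$ vertices. Say that a \emph{collision} occurs if this endpoint is an already known vertex outside level $1$. The probability of any collision is at most $16K^2/(M-4K)\le32K^2/M$.

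Without collisions, each known vertex outside level $1$ was discovered through a unique edge, so the known vertices form a forest rooted in level $1$. When a vertex of level strictly between $1$ and $n$ is opened, three further edges are exposed. Two of them continue in the direction, up or down, in which the vertex was entered, and one reverses it.

Call a known vertex a \emph{seed} if it has level $\lfloor n/2\rfloor$ and none of its ancestors does. Call the strict descendants of seeds \emph{blind}. Every known vertex of level $n$ is blind. We help the explorer by telling it the level of each vertex that is not blind.

Consider a modified game with no collisions, in which each seed is the root of an infinite ternary tree with independent uniform positions. In these trees, the reversing child of each vertex is chosen uniformly and independently, and is never revealed. These choices define a level in $\mathbb Z$ for each blind vertex. Positions in the maze are independent of the matchings, so the two games can be coupled to agree until either a collision occurs or a blind vertex of level $1$ or $n$ is reached.

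In the modified game, everything the explorer sees is independent of the reversing choices. Condition on what it sees. This determines at most $4K$ blind vertices, each at depth at most $\tau$ below its seed. Along the path from the seed to one of them, the level increments $\varsigma_1,\varsigma_2,\dots\in\{\pm1\}$ form a Markov chain. It starts from $\varsigma_0=1$ and keeps its value with probability $2/3$, so $\E[\varsigma_{j+1}\mid\varsigma_j]=\varsigma_j/3$. Thus
\[
\sum_{i=1}^j\varsigma_i+\frac{\varsigma_j-\varsigma_0}2
\]
is a martingale with increments bounded by $2$. Reaching level $1$ or $n$ requires it to have absolute value at least $n/2-3\ge n/4$. By Azuma's inequality, this has probability at most $2\exp(-n^2/(128\tau))\le2e^{-b}$. A union bound over the blind vertices completes the proof.
\end{proof}

\subsection{From Queries to Exploration}

Say that $x\in\R^d$ \emph{points at} the vertex $a$ of block $v$ if $\norm{x_v}\le2$ and $\ip{x_v,z_a}\ge1/5$. Call a label \emph{public} if it lies in part (i) of a route or on a segment $[0,\pm e_1]$. The densities of these labels do not depend on the maze. On $\mathcal A$, the following two facts hold.
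\begin{enumerate}[label=(F\arabic*),itemsep=0em]
\item Suppose that $y$ is neither public nor in a gate, and that $x_v$ lies in the support of $q_y$. Then $x$ points at a maze vertex that is an endpoint of the segment carrying $y$. For $y=\star$, it points at $\star$. Indeed, the center of $q_y$ is a convex combination that gives weight at least $1/4$ to such an endpoint, and $1/4-1/400-1/100>1/5$.
\item A point $x$ points at no more than $134$ vertices of any block. Indeed, if it points at $j$ of them, then summing the inner products gives $j/5\le2\sqrt{j+j^2/400}$.
\end{enumerate}

\begin{proposition}\label{prop:rounds}
Let $\hat x$ be the output of an algorithm of width $W$ that uses fewer than $T\tau$ rounds on the potential $U$, and let $v_0$ be a fixed block of stage $T$. The probability that $\mathcal A$ holds and $\hat x$ points at the vertex $\star$ of $v_0$ is $\mathcal O(1/X)$.
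\end{proposition}

\begin{proof}
Treat the output as a query in one additional round. There are then at most $T\tau\le d\kappa$ rounds, and at most $X$ queries.

\textbf{An ideal run.} We run the algorithm, with the same seed, against a simulated oracle that plays the game of Lemma~\ref{lem:maze} in every block. A block \emph{starts} at time zero if it is in stage $1$, and otherwise as soon as one of its parents finishes. At that time its vertices of level $1$ become known. In each round, for each query and each started and unfinished block, we open the known vertices at which the query points. If there are more than $134$, we open only $134$ of them, chosen by a fixed rule from their positions. A block \emph{finishes} when a vertex of level $n$ becomes known, and then its whole maze becomes known, including $\star$.

The simulated answer is computed from~\eqref{eq:formula}, keeping only the following labels:
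\begin{itemize}[itemsep=0em]
\item the public labels;
\item in started blocks, the labels on the segments from $\pm e_1$ to level $1$;
\item the labels on edges incident to opened vertices;
\item all labels of finished blocks.
\end{itemize}
Each matching edge lies on exactly two routes, and its grid of centers is symmetric under reversal. Its contribution therefore depends only on the unordered pair of its endpoints. So the simulated answer is a function of what has been revealed in the games.

\textbf{The two runs agree.} Say that a query is a \emph{guess} if it points at a vertex that was unknown at the start of its round. Suppose that $\mathcal A$ holds and that $x$ is not a guess. We claim that the simulated germ at $x$ is the true one. The germ of~\eqref{eq:formula} involves only labels whose supports contain the relevant coordinate $x_v$. If such a label is neither public nor in a gate, then (F1) and (F2) show that it has been kept. The gates of stage $1$ are always kept. Any other gate enters~\eqref{eq:formula} through a term $\tilde\nu_{uv}$ multiplied by $\tilde\omega_u$. The germ of $\tilde\omega_u$ vanishes unless $x$ points at the vertex $\star$ of $u$. In that case $u$ has finished, so $v$ has started and its gates have been kept. This proves the claim. On $\mathcal A$, the true and ideal runs thus make the same queries up to and including the first guess.

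\textbf{Guesses are unlikely.} In the ideal run, conditionally on everything revealed so far, the position of each unknown vertex is uniform on the sphere. A given query points at it with probability at most $e^{-b/200}$. The probability of any guess is therefore at most $XN(nM+1)\,e^{-b/200}\le1/X$.

\textbf{Blocks finish slowly.} Fix a block $v$. Until it finishes, the ideal run depends on its maze only through the game in that block. We may regard the seed and the other mazes as the private randomness of an explorer, and apply Lemma~\ref{lem:maze} with $K=134X$. By a union bound, except with probability
\[
N\,(32K^2/M+8Ke^{-b})=\mathcal O(1/X)\,,
\]
no block finishes within $\tau$ rounds of its start. By induction on the stage, no block of stage $T$ has then finished by the end of round $T\tau$.

On this event the vertex $\star$ of $v_0$ remains unknown throughout, so an output that points at it is a guess.
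\end{proof}

\section{Proof of the Main Results}\label{app:final}

\subsection{The Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On $\mathcal A$, consider the rescaled potential $x\mapsto U(x/\sqrt L)$, with $L=C_1b^{24}$ as in Lemma~\ref{lem:smooth}. It is $1$-smooth. By Proposition~\ref{prop:LO}, its Gibbs measure satisfies $\mathsf{LO}(\alpha)$ with a constant
\[
\mathcal O(L\,b^4n^2)\le b^{30}n^2\le\kappa\,.
\]
By Lemma~\ref{lem:normal}, its first moment is at most $\sqrt{2dL}\le d$, and the remaining parts of Assumption~\ref{as:class} hold with $\pi_0=\mathcal N(0,LI_d)$. Thus the rescaled potential belongs to $\cU_\alpha(d,\kappa,\Delta)$. The rescaling and $\pi_0$ do not depend on the mazes, so an algorithm for this class gives an algorithm for $U$ with the same width, number of rounds and error.

By~\eqref{eq:params} and the choice of $n$ and $\tau$,
\[
T\tau\gtrsim\Bigl(\frac\Delta{b^2}\Bigr)^{1-\vartheta}\,\frac\kappa{b^{31}}\ge\frac{\kappa\,\Delta^{2/\alpha-1}}{b^{33}}\,.
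\]
For large $C$, the algorithm therefore uses fewer than $T\tau$ rounds. Let $B$ be the set of points that point at the vertex $\star$ of $v_0$. By Proposition~\ref{prop:rounds} and $\mathbb P(\mathcal A)\ge1/2$, there is a realization of the mazes in $\mathcal A$ for which the output lies in $B$ with probability $\mathcal O(1/X)$. However, $B$ contains the support of $Q_{y^\star}$, so
\[
\pi(B)\ge m(y^\star)=1/Z\ge1-N\epsilon\ge1-1/X\,.
\]
The error on this target is at least $1-\mathcal O(1/X)\ge0.99$.
\end{proof}

\subsection{The Upper Bound}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Start from $\pi_0$ and run the proximal sampler with step size $1/2$. Given $x$, one iteration draws $x'\sim\mathcal N(x,I_d/2)$, and then draws the next iterate from the density proportional to $\exp(-U(\cdot)-\norm{\cdot-x'}^2)$. By the convergence theorems of~\cite{CCSW22} under $\mathsf{LO}(\alpha)$ and under a log-Sobolev inequality, the exact chain reaches $\mathcal R_2\le\delta^2/4$ after
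\[
J=\mathcal O\bigl(\kappa\,(\Delta^{2/\alpha-1}\log\Delta+\log(1/\delta))\bigr)
\]
iterations. Its error is then at most $\delta/2$.

Every exact iterate is within $\mathcal R_2$-divergence $\Delta$ of $\pi$. Also, $\pi$ has exponential tails at scale $\sqrt\kappa$ by the Poincar\'e inequality. So, except with probability $\delta/4$, all of the points $x'$ have polynomially bounded norm.

The inner potential has Hessian between $I_d$ and $3I_d$. Gradient descent therefore finds its minimizer to polynomial accuracy in logarithmically many rounds. From there, the parallel Langevin algorithm of~\cite{ACV24} samples the inner density within total variation distance $\eta$, using $\mathrm{polylog}(d/\eta)$ rounds of $\mathrm{poly}(d/\eta)$ gradient queries. Take $\eta=\delta/(4J)$ and add the errors.
\end{proof}

Corollary~\ref{cor:tight} follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:upper}. For its last statement, take $\Delta=d$ in the former and $\Delta=\mathcal O(d\log d)$ in the latter.

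\end{document}
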